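\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P^1}\newcommand{\mP}{\mathrm P}\newcommand{\No}{\mathrm N}
\newcommand{\p}{\mathfrak p}\newcommand{\q}{\mathfrak q}\newcommand{\n}{\mathfrak n}\newcommand{\fl}{\mathfrak l}
\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}\newcommand{\cN}{\mathcal N}\newcommand{\cS}{\mathcal S}\newcommand{\cV}{\mathcal V}
\newcommand{\bH}{\mathbf H}\newcommand{\bl}{\boldsymbol\lambda}\newcommand{\one}{\mathbf 1}
\newcommand{\St}{\mathrm{St}}\newcommand{\Iw}{\mathrm{Iw}}\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\an}{\mathrm{an}}\newcommand{\alg}{\mathrm{alg}}\newcommand{\cc}{\mathsf c}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\tr}{tr}
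\DeclareMathOperator{\Nrd}{Nrd}\DeclareMathOperator{\inv}{inv}\DeclareMathOperator{\Sel}{Sel}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{thmx}{Theorem}\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Factorization and algebraicity of plectic points in arbitrary signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/F$ be a quadratic extension of any signature of a totally real field. Under a mild parity hypothesis, we show that each partial Frobenius component of a plectic Stark--Heegner point for $E/F$ is a rational multiple of a tensor product of two plectic points for CM extensions. For two primes and root number $-1$, we deduce that the plectic point is a rational combination of tensor products of global points, non-zero exactly in analytic rank two. For any number $r$ of primes of degree one, we deduce that a non-zero plectic point forces the Selmer rank to be at most $r$.
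\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Fornea and Gehrmann \cite{FG1} attach to a modular elliptic curve, a quadratic extension $E/F$ and $r$ primes of multiplicative reduction an element in a tensor product of $r$ groups of local points. They conjecture that this \emph{plectic Stark--Heegner point} plays in rank $r$ the role that a Heegner point plays in rank one. In \cite{FG2} they confirm part of the conjecture when $E/F$ is CM and the curve descends along a polyquadratic extension of degree $r$. This article gives results that need neither restriction.

\subsection{The conjecture}
Let $F$ be a totally real field and $A_{/F}$ a modular elliptic curve of conductor $\mathfrak f$. Let $E/F$ be a quadratic extension unramified at the primes dividing $\mathfrak f$. We write $u$ for the number of real places of $F$ that split in $E$, and $A^E$ for the quadratic twist of $A$. Fix a prime $p$ and a set $S=\{\p_1,\dots,\p_r\}$, $r\ge1$, of primes above $p$ that are inert in $E$ and of multiplicative reduction for $A$. Put $a_\p=1$ if the reduction is split and $a_\p=-1$ otherwise. Write $\mathfrak f=\p_1\cdots\p_r\,\n^\sharp\n^\flat$, where the primes dividing $\n^\sharp$ split in $E$ and those dividing $\n^\flat$ are inert.

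\begin{assumption}[Plectic Heegner hypothesis]\label{Heeg}
The ideal $\n^\flat$ is square-free, and its number of prime factors has the parity of $[F:\Q]-u$.
\end{assumption}

Then $\varepsilon(A/E)=(-1)^r$. Let $\widehat A(E_\p)$ be the $p$-adic completion of $A(E_\p)$ tensored with $\Q_p$. The plectic point for the trivial character is an element
\[
\mP_{A,E,S}\in\widehat A(E_{\p_1})\otimes_{\Q_p}\dots\otimes_{\Q_p}\widehat A(E_{\p_r}).
\]
We recall its definition in Section \ref{periods}. The localization maps $\iota_\p$ give a map $\det(P_1\wedge\dots\wedge P_r)=\det(\iota_{\p_j}(P_i))$ from $\bigwedge^rA(E)_\Q$ to the same space.

\begin{conjecture}[\cite{FG1}, \cite{FG2}]\label{conj}
Suppose that $r_\alg(A/E)\ge r$. Then
\begin{itemize}
\item[(i)] $\mP_{A,E,S}$ lies in the image of $\det$;
\item[(ii)] $\mP_{A,E,S}\ne0$ implies $r_\alg(A/E)=r$.
\end{itemize}
\end{conjecture}

\subsubsection{Partial Frobenius components}
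Let $\sigma_\p$ generate $\Gal(E_\p/F_\p)$. For a partition $S=S_1\sqcup S_2$, let $\pr_{S_1,S_2}$ be the projector onto the subspace where $\sigma_\p=1$ for $\p\in S_1$ and $\sigma_\p=-1$ for $\p\in S_2$. This subspace is
\[
\bigotimes_{\p\in S_1}\widehat A(F_\p)\otimes\bigotimes_{\p\in S_2}\widehat{A^E}(F_\p).
\]
Put $s_\p=a_\p$ on $S_1$ and $s_\p=-a_\p$ on $S_2$, and call $\p$ a \emph{plus} or a \emph{minus prime} according to this sign. There is one partition with only minus primes. Its component, the \emph{minus part}, is the plectic $p$-adic invariant studied in \cite{FGM} and \cite{FG2}.

\subsection{Main results}
Besides Assumption \ref{Heeg}, the three theorems below use the following hypothesis. It is automatic if $[F:\Q]$ is even or if $E/F$ is CM.

\begin{assumption}\label{aux}
If $u$ is odd, then $A$ has multiplicative reduction at a prime $\q\notin S$.
\end{assumption}

\begin{thmx}[Algebraicity in rank two]\label{thmA}
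Suppose that $r=2$ and $\varepsilon(A/F)=-1$. Then
\[
\mP_{A,E,S}\ne0\iff r_\an(A/E)=2.
\]
In that case $A(F)$ and $A^E(F)$ have rank one. For points $P\in A(F)$ and $P'\in A^E(F)$ of infinite order, there are $c_1,c_2\in\Q^\times$ with
\[
\mP_{A,E,S}=c_1\cdot\iota_{\p_1}(P)\otimes\iota_{\p_2}(P')-c_2\cdot\iota_{\p_1}(P')\otimes\iota_{\p_2}(P).
\]
\end{thmx}

Write $\Sel(A/F)=H^1_f(F,V_pA)$. Its dimension is the corank of the $p^\infty$-Selmer group.

\begin{thmx}[Arithmetic significance in every rank]\label{thmB}
Suppose that $\pr_{S_1,S_2}(\mP_{A,E,S})\ne0$ and that $F_\p=\Q_p$ for every plus prime $\p$. Then
\[
\dim\Sel(A/F)\le|S_1|\qquad\text{and}\qquad\dim\Sel(A^E/F)\le|S_2|.
\]
In particular, $\dim\Sel(A/E)\le r$ in each of the following cases:
\begin{itemize}
\item the minus part of $\mP_{A,E,S}$ is non-zero;
\item $\mP_{A,E,S}\neq0$ and $F_\p=\Q_p$ for all $\p\in S$.
\end{itemize}
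\end{thmx}

Both theorems rest on the next one. When $S$ is empty, $\mP_{A,E,\emptyset}\in\Q$ denotes a toric period, which is non-zero exactly when $L(A/E,1)\neq0$.

\begin{thmx}[Factorization]\label{thmC}
If $\varepsilon(A/F)\ne(-1)^{|S_1|}$, then $\pr_{S_1,S_2}(\mP_{A,E,S})=0$. Otherwise there are CM extensions $E_1,E_2$ of $F$ and $C\in\Q^\times$ such that $(A,E_1,S_1)$ and $(A^E,E_2,S_2)$ satisfy the plectic Heegner hypothesis, the twists $A^{E_1}$ and $(A^E)^{E_2}$ have analytic rank zero, and
\[
\pr_{S_1,S_2}(\mP_{A,E,S})=C\cdot\pr_{S_1,\emptyset}(\mP_{A,E_1,S_1})\otimes\pr_{S_2,\emptyset}(\mP_{A^E,E_2,S_2}).
\]
\end{thmx}

\begin{remark}
Theorem \ref{thmB} proves Conjecture \ref{conj}(ii) for primes of degree one, and its minus part for primes of any degree. There is no condition on $p$ or on $A[p]$. In the setting of Theorem \ref{thmA}, each component of the plectic point is a rational multiple of the same component of $\det(P\wedge P')$. Conjecture \ref{conj}(i) predicts in addition that $c_1=c_2$, which we do not prove. This equality plays no role for the minus part. So, for $r=2$ and $\varepsilon(A/F)=-1$, we obtain with rational coefficients the algebraicity that Fornea, Guitart and Masdeu \cite{FGM} conjectured and tested numerically for non-CM extensions of real quadratic fields.
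\end{remark}

\begin{remark}
For $r=1$, $F=\Q$ and a plus prime, Theorem \ref{thmC} goes back to Bertolini--Darmon \cite{BD} and Longo--Vigni \cite{LV}. The algebraicity theorem of \cite{FG2} concerns a norm of the minus part, over a quadratic extension of $\Q$. A result like Theorem \ref{thmB} is proved in \cite{FG3} for the mock plectic invariants of imaginary quadratic fields \cite{DF}.
\end{remark}

\subsubsection{The method}
We choose two auxiliary twists of $A$ of analytic rank zero. The four twists at hand can be split into two pairs in several ways, and each splitting gives a relative trace formula with two tori. The geometric sides agree, because both are sums of Fourier coefficients of a single weight one form, which is induced from three different fields. They still agree after the terms are weighted by $p$-adic logarithms, and the weighted spectral sides are products of plectic points. No square root is taken, which is why $C$ is rational.

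Trace formulas with two different tori, and the invariant that indexes their terms, are taken from Howard--Shnidman \cite{HS}. Intersection numbers of toric cycles are related to weight one Hilbert forms in \cite{Br} and \cite{DJ}. Darmon--Pozzi--Vonk \cite{DPV} obtained Stark--Heegner points from logarithmically weighted sums of this kind in an Eisenstein setting. Our treatment of plus primes follows the use of weight derivatives in \cite{BD} and \cite{HM}, and of principal series in \cite{GR}. Theorem \ref{thmB} comes from applying Kolyvagin's method to each factor. The Galois cohomology classes involved are of the kind introduced in \cite{DF} and \cite{Fo}; we give a construction that avoids the residual hypotheses of \cite{Fo}.

\section{Preliminaries}
We collect the local modules and cohomology groups used later. The partition of $S$, and hence the signs $s_\p$, are fixed. Haar measures take rational values on compact open sets.

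\subsection{Local modules}\label{local}
Let $\p\in S$, with uniformizer $\varpi$ and Tate period $q_\p$. Choose a non-zero continuous homomorphism
\[
l=l_\p\colon E_\p^\times\to\Z_p\qquad\text{with}\qquad l(q_\p)=0,\quad l(\bar x)=s_\p\,l(x).
\]
Through Tate's uniformization, these are, up to scalars, the non-zero linear forms on the eigenspace $\sigma_\p=a_\p s_\p$ of $\widehat A(E_\p)$. The forms $l_S=\otimes_\p l_\p$ therefore separate the elements in the image of $\pr_{S_1,S_2}$.

All modules over $G_\p=\mathrm{PGL}_2(F_\p)$ introduced before \eqref{jminus} carry their natural action \emph{twisted by} $g\mapsto a_\p^{\ord\det g}$. We write $\one$ for $\Z_p$ with this action, and $\St=C(\PP,\Z_p)/\Z_p$, where $\PP=\PP(F_\p)$ is the set of ends of the Bruhat--Tits tree. Let $\cV$ be the free module on the vertices. Let $\cD$ be the module generated by the oriented edges, with $\bar e=-e$. Sending $e$ to the indicator function $1_e$ of the ends beyond $e$ gives the second of the standard exact sequences
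\begin{equation}\label{tree}
0\to\cD\to\cV\to\one\to0,\qquad 0\to\cV\to\cD\to\St^{\mathrm{sm}}\to0.
\end{equation}
Here $\St^{\mathrm{sm}}$ consists of the locally constant functions; it agrees with $\St$ modulo $p^m$.

If $\p$ is a minus prime, put $W_\p=\cE_\p=\St$ and $\delta_e=1_e$.

Suppose that $\p$ is a plus prime. Let $\cN$ be the set of non-zero nilpotent matrices, so that $\cN/F_\p^\times=\PP$. For a homomorphism $l'\colon F_\p^\times\to\Z_p$, let $\cE(l')$ consist of the pairs $(\varphi,c)\in C(\cN,\Z_p)/\Z_p\times\Z_p$ with $\varphi(a\nu)=\varphi(\nu)+c\,l'(a)$. It is an extension of $\one$ by $\St$ whose class is linear in $l'$. Put $\cE_\p=\cE(l)$.

Let $\cN_v\subset\cN$ be the set of matrices that are primitive in the maximal order of the vertex $v$. With $\epsilon=\epsilon_\p$ and $\epsilon^2=0$, define
\[
I_v=\big\{\varphi\in C(\cN_v,\Z_p[\epsilon]):\ \varphi(a\nu)=(1+\epsilon l(a))\varphi(\nu)\ \text{for}\ a\in\mathcal O_{F_\p}^\times\big\}.
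\]
Put $W_\p=\cI=\bigoplus_vI_v$. Both $\epsilon\cI$ and $\cI/\epsilon\cI$ are isomorphic to $\cB=\bigoplus_vC(\PP,\Z_p)$. Let $\delta_e=\epsilon1_e$, placed at the source of $e$. A function has \emph{level} $k$ if it depends only on $\nu$ modulo $\varpi^k$. The equivariant operator
\[
(U\varphi)(v,\nu)=\sum_{v'}\varphi(v',\varpi\nu),
\]
where $v'$ runs over the neighbours of $v$ not in the direction of the end $\nu$, preserves each level $k\geq1$.

\begin{lemma}\label{U}
\begin{itemize}
\item[(a)] On $\cB$, the operator $U$ lowers every level $k\ge2$ by one.
\item[(b)] The level one part of $\cB$ is free on the oriented edges. On it, the sum of $U$ and the involution $e\mapsto\bar e$ factors through $\cV$.
\item[(c)] Summation over $v$ gives an exact sequence $0\to\cB\xrightarrow{U-1}\cB\to C(\PP,\Z_p)\to0$.
\end{itemize}
\end{lemma}
\begin{proof}
Parts (a) and (b) are read off from the definition. For (c), fix an end and match each vertex with the edge that leaves it towards that end. The sequence becomes the augmented chain complex of the tree. On a finite subtree this identification is locally constant in the end.
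\end{proof}

\subsubsection{Non-split tori}
An embedding $E_\p\to M_2(F_\p)$ determines a compact torus with a fixed vertex $v_0$, an idempotent $y\in M_2(E_\p)$, and a fixed point $\tau\in\PP(E_\p)$. Define $\lambda\in\cE_\p$ and $\bl\in W_\p$ by
\[
\lambda(z)=\bl(z)=l\Big(\frac{z-\tau}{z-\bar\tau}\Big)\quad(s_\p=-1),
\]
\[
\lambda(\nu)=l(\tr(y\nu)),\qquad\bl=1+\epsilon\lambda\in I_{v_0}\quad(s_\p=+1).
\]
These vectors are fixed by the torus. In both cases $\lambda$ is the function $2l(z-\tau)$, written in homogeneous coordinates and taken modulo constants.

\subsubsection{Split tori}
Let $T'_\p$ be the split torus of a rank one idempotent $y'\in M_2(F_\p)$, and put $y_g=gy'g^{-1}$. Let $\omega^\circ_\p$ be the unramified character with $\omega_\p^\circ(\varpi)=-s_\p a_\p$. Let $\cS_\p$ be the module of locally constant $\Z$-valued functions on $G_\p$ that are compactly supported modulo $T'_\p$ and satisfy $\xi(gt')=\omega_\p^\circ(\det t')\xi(g)$. The group acts by left translation. We define maps $j_n$ from $W_\p/p^m$ to $\cS_\p/p^m$. For a minus prime,
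\begin{equation}\label{jminus}
(j_n\varphi)(g)=\omega_\p^\circ(\det g)\big(\varphi(\operatorname{im}y_g)-\varphi(\ker y_g)\big).
\end{equation}
For a plus prime, $j_n$ is defined on the functions $\varphi=\varphi_0+\epsilon\varphi_1$ of level $n$, by
\[
(j_n\varphi)(g)=\omega_\p^\circ(\det g)\sum_v(-1)^{n+d(v,v_0)}\varphi_1(v,\varpi^ny_g).
\]
The sum is over the vertices at distance $n$ from the axis of $y_g$. At such a vertex $\varpi^ny_g$ is primitive and congruent to a nilpotent matrix modulo $\varpi^n$, so the formula makes sense. The maps $j_n$ are equivariant by the choice of $\omega^\circ_\p$. For a plus prime $j_{n+1}=j_n\circ U$, since a vertex at distance $n+1$ from the axis has exactly one neighbour at distance $n$.

For $x\in E_\p$ of trace one, put
\[
\Phi_{\p,n}(x)=2l(x)\quad(s_\p=-1),\qquad\Phi_{\p,n}(x)=l(\varpi^nx)\cdot1_{\ord(x)=-n}\quad(s_\p=+1).
\]
The first function equals $l(-x/\bar x)$, so it tends to $0$ as $|x|\to\infty$.

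\begin{lemma}\label{split}
\begin{itemize}
\item[(a)] For large even $n$ we have $(j_n\bl)(g)\equiv\pm\omega_\p^\circ(\det g)\,\Phi_{\p,n}(\tr(yy_g))$ modulo $p^m$, with a fixed sign.
\item[(b)] Let $\alpha\neq0$ be a linear form on $\St^{\mathrm{sm}}\otimes\Q$ that transforms under $T'_\p$ by $\omega_\p^\circ\circ\det$. Then
\[
\int_{G_\p/T'_\p}(j_n\delta_e)(g)\,\alpha(g^{-1}1_e)\,dg
\]
is non-zero and independent of $n$. Here $j_n\delta_e\in\cS_\p$ is given by the formulas above.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Write $y_g$ as the product of a vector and a covector, with coordinates $(a,\bar a)$ and $(b,\bar b)$ in an integral eigenbasis for $y$. Then $x=\tr(yy_g)=ab$. Hence $-\ord(x)$ is the distance from $v_0$ to the axis of $y_g$, which settles the plus case. The image and the kernel of $y_g$ have coordinates $a/\bar a$ and $-\bar b/b$, whose ratio is $-x/\bar x$. This settles the minus case.

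(b) For a minus prime, $\alpha$ is a multiple of $\varphi\mapsto(j_n\varphi)(1)$, so up to a scalar the integrand is a square. For a plus prime, the integral is independent of $n$ because every equivariant map from the level one part of $\cB$ to the Steinberg representation is $U$-invariant. The support of $j_1\delta_e$ is a single orbit of the stabilizer of $e$, and the integrand is constant on it. It remains to see that the harmonic cochain $e\mapsto\alpha(1_e)$ is non-zero on the edges that point into the axis from outside. The stabilizer in $T'_\p$ of a vertex of the axis is transitive on each layer of edges hanging from that vertex. So otherwise the cochain would vanish off the axis and be constant along it. But it alternates in sign along the axis.
\end{proof}

\subsection{Cohomology}
Let $B$ be a quaternion algebra over $F$ that is split at $S$ and at exactly $u$ real places. Put $G=B^\times/F^\times$, and let $G(F)^+$ be the subgroup of totally positive reduced norm. Let $\pi$ be the transfer to $G$ of the automorphic representation of $A$, or $0$ if there is none. A \emph{Hecke operator} is a rational polynomial in the operators $T_v$, for $v$ outside a finite set that we enlarge freely. A subscript $\pi$ denotes the generalized eigenspace for the Hecke eigenvalues of $A$.

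Let $\Sigma=\Sigma^+\sqcup\Sigma^-$ be a subset of $S$, divided by sign, and let $K\subset G(\A^{\Sigma,\infty})$ be compact open. For a torsion-free $\Z_p[G_\Sigma]$-module $W$, put
\[
H^i(K,W)=\Q\otimes\varprojlim_mH^i\Big(G(F)^+,\Hom\big(\Z[G(\A^{\Sigma,\infty})/K]\otimes W,\Z/p^m\big)\Big).
\]
The groups in the limit are profinite, being dual to homology groups. So short exact sequences of modules give long exact sequences. Modulo $p^m$, the part of $\cI$ or $\cB$ of a given level is compactly induced from a finite module. Hence $\lim U^{n!}$ is an idempotent on the groups below. Whenever $W$ has factors $\cI$ or $\cB$, we take $H^i(K,W)$ to mean the \emph{ordinary part} at these factors.

Let $H_\Sigma(K)$ be the $\pi$-part of $H^u(Y,\Q)$, where $Y$ is the Shimura variety of level $K\cdot\Iw_\Sigma$ and $\Iw_\Sigma$ is an Iwahori subgroup. The $\pi$-part vanishes in the other degrees, and also if the level is maximal at a prime of $S$. The limit $H_\Sigma=\varinjlim_KH_\Sigma(K)$ contains one rational model of $\pi^{\Sigma,\infty}$ for each character of $\pi_0(G_\infty)$. Put
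\[
W_\Sigma=\bigotimes_{\p\in\Sigma}W_\p,\qquad\bH_\Sigma(K)=H^u(K,W_\Sigma)_\pi,\qquad\Lambda=\Q_p[\epsilon_\p:\p\in\Sigma^+].
\]
Pulling back along $e\mapsto\delta_e$ defines the \emph{reduction map} $\bH_\Sigma(K)\to H_\Sigma(K)\otimes\Q_p$.

\begin{lemma}\label{coh}
Let $W$ be a tensor product over $\Sigma$ of modules $\one,\St,\cE(l'),\cV,\cB,\cI$.
\begin{itemize}
\item[(a)] $H^i(K,W)$ has finite dimension. There is a Hecke operator $h$, depending only on $K$, that acts as $1$ on $\pi$ and maps $H^i(K,W)$ into its $\pi$-part.
\item[(b)] If some factor is $\cV$, then $H^i(K,W)_\pi=0$.
\item[(c)] If $k$ factors are $\one$ and the others are $\St$ or $\cB$, then $H^i(K,W)_\pi$ is $H_\Sigma(K)\otimes\Q_p$ for $i=u+k$, and is zero otherwise.
\item[(d)] $\bH_\Sigma(K)$ is free over $\Lambda$. The reduction map is surjective, with kernel $\sum_\p\epsilon_\p\bH_\Sigma(K)$.
\end{itemize}
\end{lemma}
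\begin{proof}
By Lemma \ref{U}(a), the ordinary part does not change when $\cB$ is replaced by its level one part. By \eqref{tree} and Shapiro's lemma, all these groups are then built, through a bounded number of long exact sequences, from the cohomology of Shimura varieties with maximal or Iwahori level at $\Sigma$. This gives (b), (c) and the finiteness in (a). By strong multiplicity one, some Hecke operator is $1$ on $\pi$ and $0$ on every other eigensystem of level $K\cdot\Iw_\Sigma$. Take for $h$ a large power of it.

By (c), the functor $M\mapsto H^u(K,W_\Sigma\otimes M)_\pi$ is exact on lattices in finite $\Lambda$-modules, the tensor product being over $\Z_p[\epsilon_\p]_\p$. Apply it to the inclusion of the socle in $\Lambda$ and to the injection $(\epsilon_\p)_\p\colon\Lambda/\mathrm{socle}\to\Lambda^{\Sigma^+}$. This gives the statement on reduction, and freeness follows by counting dimensions.
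\end{proof}

\section{Plectic points and toric periods}\label{periods}
We express plectic points as toric periods of ordinary classes. From here to the end of Subsection \ref{geometric}, $E$ denotes a variable quadratic extension of $F$.

\subsection{Periods of ordinary classes}
Let $E\subset B$ be inert at $\Sigma$ and split at the $u$ real places where $B$ splits. Put $T=E^\times/F^\times$. Let $\omega$ be a Hecke character of $F$ with $\omega^2=1$, unramified at $\Sigma$, and put $\chi=\omega\circ\No_{E/F}$. Let $\kappa\in H^u(K,W)$, and let $\xi\in\Z[G(\A^{\Sigma,\infty})/K]\otimes W$ be fixed by a small compact open subgroup $\Delta\subset T(\A^\infty)$. Define
\[
\int_T\kappa(\xi)=\mathrm{vol}(\Delta)\sum_{t\in T(F)^+\backslash T(\A^\infty)/\Delta}\chi(t)\cdot\kappa(t\xi)\cap[T(F)^+\cap\Delta].
\]
The last symbol is the fundamental class of $T(F)^+\cap\Delta\cong\Z^u$. Write $\bl_\Sigma=\otimes_\p\bl$ and $\lambda_\Sigma=\otimes_\p\lambda$.

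\begin{lemma}\label{per}
For $\Theta\in\bH_\Sigma(K)$, the number $\int_T\Theta(f\otimes\bl_\Sigma)$ depends only on $f$ and on the reduction $c$ of $\Theta$.
\end{lemma}
\begin{proof}
The vector $\epsilon_\p\bl$ is constant, so it lies in the submodule $\cV\subset\epsilon_\p\cI$. By Lemma \ref{coh}(b), the period of $\epsilon_\p\Theta$ vanishes. Now use Lemma \ref{coh}(d).
\end{proof}

By functoriality in $K$, this number equals $\mathrm{Per}(f\cdot c)$ for a linear form $\mathrm{Per}$ on $H_\Sigma\otimes\Q_p$. This form transforms under $T(\A^{\Sigma,\infty})$ by $\chi$, and is supported on the component of sign $\omega_\infty\circ\Nrd$. We call $B$ \emph{distinguished} for $(E,\omega)$ if $H_\Sigma$ carries a non-zero rational linear form $\alpha$ with these two properties. By the theorem of Tunnell and Saito \cite[Ch.~1]{YZZ}, $\alpha$ is unique up to scalars, and its existence determines $B$ at the finite places outside $\Sigma$. Define
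\[
X(E,\omega,\Sigma)\in\Q_p\qquad\text{by}\qquad\mathrm{Per}=X(E,\omega,\Sigma)\cdot\alpha.
\]
If $B$ is not distinguished then $\mathrm{Per}=0$, and we put $X=0$ and $\alpha=0$.

For $\Sigma=\emptyset$ the number $X$ is rational. If $B$ is distinguished, Waldspurger's theorem \cite[Ch.~1]{YZZ} says that it is non-zero exactly when $L(A/E,\chi,1)\ne0$. We put $\mP_{A,E,\emptyset}=X(E,1,\emptyset)$.

\subsection{Comparison with plectic points}
Suppose that $(A,E,\Sigma)$ satisfies Assumption \ref{Heeg}. We recall the construction of \cite[\S1.3, \S4.4]{FG1}, composed with $l_\Sigma$. The algebra $B$ has discriminant $\n^\flat$, and $K$ comes from an Eichler order of level $\n^\sharp$ containing $\mathcal O_E$. Let $c$ generate the line of trivial sign in $H_\Sigma(K)\subset H^u(K,\otimes_\p\St)$. Since $l_\p(q_\p)=0$, the equality of arithmetic and automorphic $\mathcal L$-invariants \cite{GR} provides a lift $\widetilde c\in H^u(K,\otimes_\p\cE_\p)_\pi$. It is unique by Lemma \ref{coh}(c). Then
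\begin{equation}\label{def}
l_\Sigma(\mP_{A,E,\Sigma})\doteq\int_T\widetilde c\,(1_K\otimes\lambda_\Sigma),
\end{equation}
where $\doteq$ denotes equality up to a factor in $\Q^\times$ \emph{that does not depend on the $l_\p$}. The algebra $B$ is distinguished, and $\alpha(c)\ne0$ by the test vector theorem of Gross and Prasad \cite{GP}.

\begin{proposition}\label{comp}
If $(A\otimes\omega,E,\Sigma)$ satisfies Assumption \ref{Heeg} and $B$ is distinguished, then $X(E,\omega,\Sigma)\doteq l_\Sigma(\mP_{A\otimes\omega,E,\Sigma})$.
\end{proposition}
\begin{proof}
Twisting by $\omega\circ\Nrd$, we may assume that $\omega=1$. Let $\Theta$ be a lift of $c$ of trivial sign. It generates the corresponding part of $\bH_\Sigma(K)$ freely, so each $U_\p$ acts on it by some $\upsilon_\p\in\Lambda$ with constant term $1$. By Lemmas \ref{U}(b) and \ref{coh}(b), $U_\p^2=1$ modulo $\epsilon_\p$. Hence
\[
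\upsilon_\p=1+\epsilon_\p\big(l_\p(\varpi)+b_\p\big),
\]
where $b_\p$ is a polynomial in the other variables. Multiplying the $l_\p$ by a power of $p$ amounts to rescaling the variables, so we may assume that $b_\p$ is integral.

Let $\Pi$ be the principal series of $\Z_p[\epsilon_\p]_\p$-valued functions on $\prod_{\p\in\Sigma^+}\cN$ that are homogeneous for the characters $a\mapsto1+\epsilon_\p(l_\p(a)+b_\p\ord a)$. The Koszul complex of the operators $U_\p-\upsilon_\p$ on $\otimes\cI$ resolves $\Pi$. Indeed, on the graded pieces of the $\epsilon$-adic filtration this is Lemma \ref{U}(c). The $\pi$-part of the cohomology of $W_\Sigma$ lies in the single degree $u$. Therefore $\Theta$ comes from a class in $H^u(K,\St_{\Sigma^-}\otimes\Pi)_\pi$.

Let $\Pi'\subset\Pi$ be the submodule of functions that, for every $\p$, are independent of $\nu_\p$ modulo $\epsilon_\p$. It contains the image of $\bl_{\Sigma^+}$. Taking the coefficient of $\prod\epsilon_\p$ defines a surjection
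\[
\Pi'\to\bigotimes_{\p\in\Sigma^+}\cE\big(l_\p+b_\p(0)\ord\big),\qquad\bl_{\Sigma^+}\mapsto\lambda_{\Sigma^+},
\]
where functions are identified with their restrictions to $\prod\cN_{v_0}$. This map is equivariant. To see this, note that the non-constant terms of $b_\p$ contribute multiples of some $\epsilon_{\p'}$; these are independent of $\nu_{\p'}$, and so vanish in the target. The kernel is filtered by tensor products of modules $\St$ and $\one$, each with at least one factor $\one$. By Lemma \ref{coh}(c), our class restricted to $\Pi'$ descends to the target, where it lifts $c$.

Thus $c$ lifts at $\p$ both to $\cE(l_\p+b_\p(0)\ord)$ and to $\cE(l_\p)$. The obstruction to lifting is linear in the homomorphism. For $\ord$ it is, up to a non-zero scalar, the composite of maps coming from \eqref{tree}, and these are isomorphisms on $\pi$-parts. So $b_\p(0)=0$ and the descended class is $\widetilde c$. The right side of \eqref{def} is therefore $\mathrm{Per}(c)=X\cdot\alpha(c)$.
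\end{proof}

\begin{lemma}\label{sign}
Under Assumption \ref{Heeg}, $\pr_{S_1,S_2}(\mP_{A,E,S})\ne0$ implies $\varepsilon(A/F)=(-1)^{|S_1|}$.
\end{lemma}
\begin{proof}
Choose $g\in G(F)^+$ acting on $T$ by inversion. It multiplies the fundamental class by $(-1)^u$, and $\bl_S$ by $\prod s_\p$. Hence $\mathrm{Per}(g^Sc)=(-1)^u\prod s_\p\cdot\mathrm{Per}(c)$. Modulo $T_v$, the element $g$ lies in $K_v$ for $v\nmid\mathfrak f$, and is the Atkin--Lehner element for $v\mid\n^\sharp\n^\flat$. The latter acts on $c$ by the local root number $\varepsilon_v$ if $v\mid\n^\sharp$, and by $-\varepsilon_v$ if $v\mid\n^\flat$. Since $\varepsilon_\p=-a_\p$, we have $\prod s_\p=(-1)^{|S_1|}\prod_{\p\in S}\varepsilon_\p$. Each real place has root number $-1$, so the claim follows from Assumption \ref{Heeg}.
\end{proof}

\section{A relative trace formula for plectic points}

\begin{definition}
A \emph{pair} $(E,\omega;E',\omega')$ consists of distinct quadratic extensions $E,E'$ of $F$, and characters $\omega,\omega'$ of order at most two and unramified at $S$, such that:
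\begin{itemize}
\item $E$ and $E'$ split at the same $u$ real places, and $\omega\omega'$ is odd at these places;
\item $S=\Sigma\sqcup\Sigma'$, where $E$ is inert and $E'$ is split at $\Sigma$, and conversely at $\Sigma'$;
\item $\omega'_\p=\omega^\circ_\p$ for $\p\in\Sigma$, and $\omega_\p=\omega^\circ_\p$ for $\p\in\Sigma'$.
\end{itemize}
\end{definition}

Put $L=EE'$, and let $M$ be its third quadratic subfield. It is totally real and inert at $S$. We identify $M_\p$ with the field $E_\p$ of Subsection \ref{local}; another identification changes $\Phi_{\p,n}$ at most by a sign.

Let $B$ contain $E$ and $E'$, and be split at exactly the $u$ real places above. It is split at $S$. The primed objects $T',\chi',\alpha',\bl'$ refer to $E'$. The rule $(k\otimes k')b=kbk'$ makes $B$ a one-dimensional $L$-vector space, which we identify with $L$ through $1\in B$. Let $y,y'\in B\otimes L$ be the idempotents attached to $E$ and $E'$. Put
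\[
Q(b)=\tr(yby'\bar b)\in M,\qquad\inv(\gamma)=Q(\gamma)/\Nrd(\gamma)=\tr(y\gamma y'\gamma^{-1}).
\]
Write $b$ as a matrix $(b_{ij})$, using eigenbases of $y$ and $y'$ on the two sides. The two conjugates of $Q(b)$ are then proportional to $b_{11}b_{22}$ and $-b_{12}b_{21}$. Hence $\tr_{M/F}Q=\Nrd$, and $Q(\ell b)=\No_{L/M}(\ell)Q(b)$ for $\ell\in L$.

Let $D,D'\subset\mathcal H^u$ be the products of the oriented geodesics of $T$ and $T'$, where $\mathcal H$ is the upper half-plane. For $\gamma\in G(F)^+$, let $i(\gamma)\in\{0,\pm1\}$ be the intersection number of $D$ and $\gamma D'$. For $f\in C_c^\infty(G(\A^{S,\infty}),\Q)$ and $x\in M$ of trace one, put
\[
O(f,x)=\sum_{\inv(\gamma)=x}i(\gamma)\prod_{\p\in S}\omega_\p^\circ(\Nrd\gamma)\int_{(T\times T')(\A^{S,\infty})}f(t\gamma t')\chi(t)\chi'(t')\,dt\,dt',
\]
where $\gamma$ runs over $T(F)^+\backslash G(F)^+/T'(F)^+$. We study the sum
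\begin{equation}\label{J}
J(f)=\lim_{n\to\infty}\ \sum_xO(f,x)\prod_{\p\in S}\Phi_{\p,n!}(x)\in\Q_p.
\end{equation}

\subsection{The spectral side}

\begin{proposition}\label{spectral}
Suppose that $\Sigma'=\emptyset$ or $u=0$. Then \eqref{J} converges. For every $f$ there are a Hecke operator $h_0$ acting as $1$ on $\pi$ and a number $b(f)\in\Q$, both independent of the $l_\p$, such that
\[
J(f*h)=b(f)\cdot X(E,\omega,\Sigma)\cdot X(E',\omega',\Sigma')
\]
for every multiple $h$ of $h_0$ acting as $1$ on $\pi$. If $B$ is distinguished for both $(E,\omega)$ and $(E',\omega')$, then $b(f)\ne0$ for some $f$.
\end{proposition}
\begin{proof}
Write $X,X'$ for the two periods. Choose a neat $K$ that fixes $f$ on the right, and scale $f$ to be integral. Define a rational linear form on $H_S$ by
\[
\beta'(c)=\int_{G_\Sigma/T'_\Sigma}\prod_{\p\in\Sigma}(j_n\delta_e)(g_\p)\cdot\alpha'(g^{-1}c)\,dg.
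\]
Define $\beta$ in the same way from $\alpha$ and $\Sigma'$. By Lemma \ref{split}(b), these forms do not depend on $n$, and they are non-zero when $\alpha$ and $\alpha'$ are. We shall find $c_0\in H_S(K)\otimes\Q_p$ with
\begin{equation}\label{goal}
J(f*h)\doteq X\cdot\beta(f\cdot c_0),\qquad\langle c_0,-\rangle\doteq X'\cdot\beta'\quad\text{on }H_S(K),
\end{equation}
where $\langle\,,\rangle$ is the Poincar\'e pairing.

This suffices. Indeed, $c_0\doteq X'c'$, where $c'$ is the rational class dual to $\beta'$, so we may take $b(f)\doteq\beta(f\cdot c')$. In the distinguished case $c'\neq0$ for small $K$. The Poincar\'e pairing matches opposite signs at each of the $u$ places, so $c'$ has sign $\omega_\infty\circ\Nrd$. That component of $H_S$ is irreducible, and hence $\beta(f\cdot c')\ne0$ for some $f$.

Let $\cS=\cS^\Sigma\otimes\bigotimes_{\p\in\Sigma}\cS_\p$ be the module of locally constant $\Z$-valued functions on $G(\A^\infty)$ that are compactly supported modulo $T'(\A^\infty)$ and transform on the right by $\chi'$. For $gK\in G(\A^{S,\infty})/K$, put
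\[
\xi_g(\gamma)=\int_{T'(\A^{S,\infty})}1_{gK}(\gamma t')\chi'(t')\,dt',
\]
with the measure that gives $K\cap T'(\A^{S,\infty})$ volume one.

\smallskip\noindent\emph{Case 1: $\Sigma'=\emptyset$.}
The smooth simplices of $\mathcal H^u$ that are transverse to all $\gamma D'$ span a resolution of $\Z$ by $G(F)^+$-modules. So the cocycle
\[
\theta(\varsigma)(\xi)=\sum_{\gamma\in G(F)^+/T'(F)^+}(\varsigma\cdot\gamma D')\,\xi(\gamma)
\]
defines a class $\theta\in H^u(G(F)^+,\Hom(\cS,\Z))$. The sum is finite, because the $G(F)$-conjugacy class of a generator of $E'$ is discrete in $B\otimes\A$. Unfolding gives
\begin{equation}\label{unfold}
\int_T\theta(\xi)=\sum_{\gamma\in T(F)^+\backslash G(F)^+/T'(F)^+}i(\gamma)\int_{T(\A^\infty)}\chi(t)\xi(t\gamma)\,dt.
\end{equation}
Pull $\theta$ back modulo $p^m$ along $gK\mapsto\xi_g$ and the maps $j_n$. On functions of a fixed level, this gives classes $\theta_n$ in a finite group, with $\theta_{n+1}=\prod_\p U_\p\cdot\theta_n$. Hence $\theta_{n!}$ converges to an ordinary class $\Theta\in H^u(K,W_S)$. By \eqref{unfold} and Lemma \ref{split}(a), the limit \eqref{J} exists and $J(f)\doteq\int_T\Theta(f\otimes\bl_S)$.

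Take $h_0$ as in Lemma \ref{coh}(a), and let $c_0$ be the reduction of $h\Theta\in\bH_S(K)$. Lemma \ref{per} gives the first half of \eqref{goal}. The reduction of $\theta_n$ is Poincar\'e dual to a sum of translates of the compact $\chi'$-twisted cycle of $T'$, weighted by $\prod_\p j_n\delta_e$. This gives the second half.

\smallskip\noindent\emph{Case 2: $u=0$.}
The group $G(F)$ acts freely, with finite quotient, on the product of $G(\A^{S,\infty})/K$ with the trees at $S$. We use only the cells that are a vertex at every plus prime. Let $C_m$ be the group of $G(F)$-invariant cochains on these cells with values in
\[
\Hom\big(\St_{\Sigma^-}\otimes I_{\Sigma^+},\Z/p^m\big)\otimes\St_{\Sigma'^-}\otimes I_{\Sigma'^+},
\]
where $I$ stands for $I_v$ at the relevant vertex. We make $C_m$ a complex by taking coboundaries in the directions $\Sigma^-$ and boundaries in the directions $\Sigma'^-$. An edge has degree $1$ in the former and degree $-1$ in the latter. Each $U_\p$ acts, by transposition if $\p\in\Sigma^+$. Let $\mathbb H^i$ be the ordinary part of $\Q\otimes\varprojlim_mH^i(C_m)$. Exchanging $\Sigma$ and $\Sigma'$ gives a complex $C'_m$. Summation over orbits of cells gives a pairing of complexes $C'_m\times C_m\to\Z/p^m$, for which the Hecke operators are self-adjoint.

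To compute $\mathbb H^i$, consider at a minus prime the chain complex of the tree with coefficients in $\St^{\mathrm{sm}}$. It resolves $\St^{\mathrm{sm}}$. By \eqref{tree}, so does its subcomplex $\bigoplus_e\Z_p\,e\otimes1_e\to\bigoplus_v\St_v$, where $\St_v$ is spanned by the $1_e$ with $e$ leaving $v$. We may therefore use this subcomplex instead. Its edge term is the module on unoriented edges, which has no non-zero map to $\pi_\p$. Its vertex term has a one-dimensional space of such maps.

The proof of Lemma \ref{coh} now applies. It shows that $\mathbb H^i$ has finite dimension, that a suitable $h_0$ maps it into $\mathbb H^i_\pi$, and that $\mathbb H^i_\pi=0$ for $i\ne0$. It also shows that the map
\begin{equation}\label{socle}
\bH_\Sigma(K\cdot\Iw_{\Sigma'})\to\mathbb H^0_\pi,
\end{equation}
which at each prime of $\Sigma'$ turns a function $c$ on oriented edges into the cochain $v\mapsto\sum_{e\text{ leaving }v}c(e)\delta_e$, is an isomorphism onto the part killed by the $\epsilon_\p$ with $\p\in\Sigma'^+$.

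Define cochains supported on vertices by
\begin{align*}
Z'_n(gK,v)&=\sum_{\gamma\in G(F)/T'(F)}\xi_g(\gamma)\cdot j_n(-)(\gamma)\otimes\gamma\bl'_{\Sigma'},\\
Z_n(gK,v)&=\sum_{\gamma\in G(F)/T(F)}\int_{T(\A^{S,\infty})}f(t\gamma^{-1}g)\chi(t)\,dt\cdot j_n(-)(\gamma)\otimes\gamma\bl_\Sigma.
\end{align*}
In the first sum, $j_n$ is taken at $\Sigma$, and $\gamma$ must send the vertex fixed by $T'_\p$ to $v_\p$ for each $\p\in\Sigma'$. The second sum is symmetric. Since $Z'_n$ does not depend on $v_\p$ for $\p\in\Sigma^-$, it is a cocycle, and so is $Z_n$. As in Case 1, along $n!$ they converge to ordinary cocycles $Z'\in\varprojlim C_m$ and $Z\in\varprojlim C'_m$. In the pairing of $Z_n$ with $Z'_n$, the two cosets determine $v$. The pairing thus unfolds to a sum over $T(F)\backslash G(F)/T'(F)$, and Lemma \ref{split}(a) gives $J(f*h)\doteq\langle Z,hZ'\rangle$.

For $\p\in\Sigma'^+$, the cocycle $\epsilon_\p Z'$ comes from the complex with constant coefficients at $\p$, whose $\pi$-part vanishes. So $hZ'$ is the image under \eqref{socle} of a class $\Theta$. Let $c_0$ be its reduction. Unfolding $Z$ and using Lemma \ref{per}, we get $\langle Z,\Theta\rangle\doteq X\beta(f\cdot c_0)$. By symmetry, if $\Theta'\in\bH_{\Sigma'}(K\cdot\Iw_\Sigma)$ has reduction $c$, then $\langle\Theta',hZ'\rangle\doteq X'\beta'(c)$. On the other hand, $\langle\Theta',hZ'\rangle=\langle\Theta',\Theta\rangle\doteq\langle c,c_0\rangle$ by the definition of \eqref{socle}. This proves \eqref{goal}.
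\end{proof}

\subsection{The geometric side}\label{geometric}
A \emph{parameter} of a pair is a representation $\rho=\Ind_L^M\psi$, where $\psi$ is a finite order Hecke character of $L$ whose restrictions to $\A_E^\times$ and $\A_{E'}^\times$ are $\chi$ and $\chi'$. If $\psi^*$ is the conjugate of $\psi$ over $M$, then comparing $\psi\circ\No_{L/E}$ with $\psi\circ\No_{L/E'}$ gives
\begin{equation}\label{psi}
\psi/\psi^*=\omega\omega'\circ\No_{L/F}.
\end{equation}

\begin{lemma}\label{exists}
Every pair has a parameter.
\end{lemma}
\begin{proof}
Inside the idele class group of $L$, those of $E$ and $E'$ generate a closed subgroup, and they intersect in that of $F$. Both $\chi$ and $\chi'$ are trivial on this intersection, so they have a common unitary extension $\psi_0$. On the identity component of $L_\infty^\times$ we have $\psi_0=\kappa_\infty\circ\No_{L/M}$, for a character $\kappa_\infty$ of the identity component of $M_\infty^\times/F_\infty^\times$. This character is trivial on a subgroup of finite index of the units. By Chevalley's congruence theorem for units, it extends to a character $\kappa$ of $\A_M^\times/M^\times\A_F^\times$. Take $\psi=\psi_0\cdot(\kappa\circ\No_{L/M})^{-1}$.
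\end{proof}

\begin{proposition}\label{transfer}
Suppose that two pairs have the same field $M$ and a common parameter. For each $(B,f)$ belonging to the first pair, there are finitely many $(B_i,f_i)$ belonging to the second such that
\[
O(f*h,x)=\sum_iO(f_i*h,x)
\]
for all $x$ and all Hecke operators $h$ supported outside some finite set.
\end{proposition}
\begin{proof}
\emph{Step 1: orbits.} Write $E=F(\mathbf i)$ and $E'=F(\mathbf i')$, with $\mathbf i^2=d$ and $\mathbf i'^2=d'$. The relation $\mathbf i\mathbf i'+\mathbf i'\mathbf i=2t$ defines a quaternion algebra exactly when $t^2\ne dd'$, and in it $\inv(1)=(1+t/\sqrt{dd'})/2$. By the Skolem--Noether theorem, every $x\in M^\times$ of trace one is therefore the invariant of exactly one double coset in exactly one quaternion algebra $B_x$. The same holds over each $F_v$, and there the double coset is a torsor under $T_v\times T'_v$.

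\smallskip\noindent\emph{Step 2: a product formula.} For a finite place $v\notin S$, put
\[
O_v(f_v,x)=\int_{\inv(\gamma)=x}f_v(\gamma)\psi_v(\gamma)\,d\gamma.
\]
For $\p\in S$ we have $L_\p=M_\p\times M_\p$. By \eqref{psi}, $\rho_\p=\mu_\p\oplus\mu_\p$ for a character $\mu_\p$, and $\psi_\p=\mu_\p\circ\No_{L/M}$. Restricting to the split torus shows that $\mu_\p|_{F_\p^\times}=\omega_\p^\circ$. As $\No_{L/M}(\gamma)=\Nrd(\gamma)\inv(\gamma)/Q(1)$, the function $\psi_\p(\gamma)\omega_\p^\circ(\Nrd\gamma)$ is a constant multiple of $\mu_\p(\inv\gamma)$.

At a real place where $E$ and $E'$ are complex, $\psi_v=1$, and $B_x$ is ramified exactly when both conjugates of $x$ are positive. At a real place where they split, write $\gamma=(\gamma_{ij})$ in oriented eigenbases, with $\det\gamma>0$. The two geodesics meet exactly when $\gamma_{11}\gamma_{22}>0>\gamma_{12}\gamma_{21}$, that is, when both conjugates of $x$ are positive. This locus has two components in $\mathrm{PGL}_2(\mathbb R)$, exchanged by conjugation by $\mathrm{diag}(-1,1)$. The conjugation reverses the intersection number, and it multiplies $\psi_v$ by $\omega_v\omega'_v(-1)=-1$. Hence $i(\gamma)=\pm\psi_\infty(\gamma)\cdot1_{x\gg0}$, with a fixed sign.

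Since $\psi(\gamma)=1$ for rational $\gamma$, we conclude that
\begin{equation}\label{product}
O(\otimes f_v,x)=C_B\cdot1_{x\gg0}\prod_{\p\in S}\mu_\p(x)\prod_{v\notin S,\ v\nmid\infty}O_v(f_v,x),\qquad C_B\in\overline\Q^\times.
\end{equation}
Both sides vanish unless $B_x\cong B$.

\smallskip\noindent\emph{Step 3: local transfer.} We allow coefficients in $\overline\Q$. Let $\mathcal K_v$ be the space of functions on $M_v^\times$ spanned by
\[
W_{c,\phi}(x)=\int_{c\No_{L/M}(\ell)=x}\phi(\ell)\psi_v(\ell)\,d\ell,\qquad c\in M_v^\times,\quad\phi\in C_c^\infty(L_v).
\]
Up to a factor $|x|^{1/2}$, this is the Kirillov model attached to $\rho_v$, and it depends only on $\rho_v$. Explicitly, it is a tensor product over the places $w\mid v$ of $M$. The factor at $w$ consists of the locally constant functions of bounded support whose germ at $0$ is
\begin{itemize}
\item zero, if $\rho_w$ is irreducible;
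\item a combination of $\mu_1$ and $\mu_2$, if $\rho_w=\mu_1\oplus\mu_2$ with $\mu_1\ne\mu_2$;
\item a combination of $\mu$ and $\mu\cdot\ord$, if $\rho_w=\mu\oplus\mu$.
\end{itemize}

We claim that, as $B_v$ and $f_v$ vary, the functions $O_v(f_v,-)$ span the restriction of $\mathcal K_v$ to the elements of trace one. Note first that the space obtained from a given $B_v$ does not depend on the embeddings. Conjugating them translates $f_v$ and multiplies $\psi_v$ by a constant.

The fibre of $\inv$ over $x$ is the disjoint union of the sets $\{b:Q(b)=ax\}/\pm1$, for $a\in F_v^\times/F_v^{\times2}$. Extend the restriction of $f_v$ to $\{\Nrd=a\}$ to a function $\phi_a\in C_c^\infty(B_v)$. Then $O_v(f_v,-)$ is a multiple of $\sum_aW_{Q(1)/a,\phi_a}$. Conversely, suppose that $W_{c,\phi}$ does not vanish on the elements of trace one. After a change of variable, $c$ has trace one. By Step 1 there are $B_v$ and embeddings with $Q(1)=c$. Let $f_v(b)=\phi(b)+\phi(-b)$ on the open subgroup $\{\Nrd b=1\}/\pm1$, and $f_v=0$ elsewhere. Then $O_v(f_v,-)$ is a non-zero multiple of $W_{c,\phi}$. This proves the claim.

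\smallskip\noindent\emph{Step 4: unramified places.} Suppose that $L$ and $\psi$ are unramified at $v$, and that $B_v$ is split, with a maximal order $R$ containing the integers of $E_v$ and $E'_v$. Then $R$ is free of rank one over $\mathcal O_{L_v}$. Since $\Nrd$ is unimodular on $R$, the form $Q$ takes a unit value on a generator. Let $h_n$ be the characteristic function of the image of $\{b\in R:\ord\Nrd b=n\}$. Up to a constant that is independent of $n$, and is $1$ for almost all $v$,
\[
O_v(h_n,x)=\sum_{\mathfrak a\subseteq\mathcal O_{L_v},\ \No_{L/M}\mathfrak a=(\varpi_v^nx)}\psi_v(\mathfrak a).
\]
This is a Dirichlet coefficient of $L(\rho_v,s)$, so it is the same for both pairs. The $h_n$ span the spherical Hecke algebra.

\smallskip\noindent\emph{Step 5: conclusion.} We may assume that $f=\otimes f_v$. Choose a finite set of places outside which both pairs are unramified and $f_v$ is the function $h_0$ of Step 4. At each place of this set, use Step 3 to write $O_v(f_v,-)$ as a sum of orbital integrals for the second pair, one for each local algebra. Expand \eqref{product}. A collection of local algebras that does not come from a global one contributes zero, because $B_x$ is global. Each of the other collections gives an algebra $B_i$ and a function $f_i$. Step 4 gives the compatibility with $h$. Finally, apply a $\Q$-linear retraction $\overline\Q\to\Q$ to the values of the $f_i$.
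\end{proof}

\subsection{Factorization of plectic points}
We return to the extension $E/F$ of the introduction.

\begin{proof}[Proof of Theorem \ref{thmC}]
By Lemma \ref{sign}, we may assume that $\varepsilon(A/F)=(-1)^{|S_1|}$. Let $\omega_1=1$, and let $\omega_2$ be the character of $E/F$. We prescribe local components of two quadratic characters $\omega_3,\omega_4$:
\[
\begin{array}{c|ccccc}
&v\mid\infty&v\in S_1&v\in S_2&v\mid\n^\sharp\n^\flat&v\text{ ramified in }E\\\hline
\omega_3&\mathrm{sgn}\cdot\omega_2&\omega_2&1&1&\omega_2\\
\omega_4&\mathrm{sgn}&\omega_2&1&\omega_2&1
\end{array}
\]
If $u$ is odd, we multiply both components at the prime $\q$ of Assumption \ref{aux} by the unramified quadratic character.

The ratio $\varepsilon(A\otimes\omega_i/F)/\varepsilon(A/F)$ has one factor $-1$ for each real place and each multiplicative prime at which $\omega_i$ is non-trivial. Let $k$ be the number of primes dividing $\n^\flat$. Modulo $2$, the number of these factors is $u+|S_1|+u$ for $\omega_3$, and $[F:\Q]+|S_1|+k+u$ for $\omega_4$. So both twists have root number $+1$. By Friedberg--Hoffstein \cite[Theorem B]{FH}, in a family of quadratic twists of root number $+1$ defined by finitely many local conditions, infinitely many members have non-zero central value. We may thus assume that $L(A\otimes\omega_3,1)L(A\otimes\omega_4,1)\ne0$, and that $\omega_2,\omega_3,\omega_4$ are independent.

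Let $E_0$, $E_1$ and $E_2$ be the fields of $\omega_3\omega_4$, $\omega_4$ and $\omega_2\omega_3$. The table shows that $E_1$ and $E_2$ are CM, and that $(A,E_1,S_1)$ and $(A^E,E_2,S_2)$ satisfy Assumption \ref{Heeg} with the same definite quaternion algebra $B'$. It also shows that
\[
(E,1;E_0,\omega_3)\qquad\text{and}\qquad(E_1,1;E_2,\omega_2)
\]
are pairs, with $(\Sigma,\Sigma')$ equal to $(S,\emptyset)$ and $(S_1,S_2)$ respectively. For both, $M$ is the field of $\omega_2\omega_3\omega_4$.

Let $\rho=\Ind\psi$ be a parameter of the first pair. By \eqref{psi}, it is irreducible and invariant under twisting by $\omega_3$. It is also invariant under $\omega_2$, and hence under $\omega_4|_M=\omega_2\omega_3|_M$. So $\rho$ is induced from a character $\psi'$ of $E_1E_2$. The tensor induction to $F$ of a representation induced from a biquadratic field is the sum of the inductions of the restrictions of the character to the two quadratic subfields other than $M$. Applying this to $\psi$ and to $\psi'$, we get
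\[
\omega_1\oplus\omega_2\oplus\omega_3\oplus\omega_4\cong\Ind_{E_1}^F\big(\psi'|_{\A_{E_1}^\times}\big)\oplus\Ind_{E_2}^F\big(\psi'|_{\A_{E_2}^\times}\big).
\]
The first summand on the right is invariant under twisting by $\omega_4$, so it is $\omega_1\oplus\omega_4$. The second is then $\omega_2\oplus\omega_3$. Thus $\rho$ is also a parameter of the second pair.

For the second pair, only $B'$ is distinguished, and it is distinguished for both tori. For the first pair, only the algebra $B$ of discriminant $\n^\flat$ is distinguished for $(E,1)$. It is also distinguished for $(E_0,\omega_3)$. Indeed, $E_0$ splits at $S$ and at $\n^\sharp$; at $\n^\flat$ it is inert and $\omega_3$ is unramified; and at the other finite places $\pi_v$ is a principal series. Hence $X(E_0,\omega_3,\emptyset)\in\Q^\times$.

Let $\mP$ and $\mP'$ be the two sides of the formula in the theorem, without the constant. Choose $f$ on $B$ with $b(f)\ne0$, and transfer it by Proposition \ref{transfer}. Then $J(f*h)=\sum_iJ(f_i*h)$. For a suitable $h$, Propositions \ref{spectral} and \ref{comp} turn this into $l_S(\mP)=C\cdot l_S(\mP')$, with $C\in\Q$ independent of the $l_\p$. So $\mP\in\Q\mP'$. Starting from $B'$ instead gives $\mP'\in\Q\mP$, and the theorem follows.
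\end{proof}

\section{Algebraicity and arithmetic significance}
We use two consequences of the work of Gross--Zagier, Zhang, Kolyvagin--Logachev and Nekov\'a\v r (\cite{YZZ}, \cite{Ne}; see \cite[\S3.2]{FG2}). First, if $E/F$ is CM, then $\mP_{A,E,\{\p\}}$ is a non-zero rational multiple of the image of a Heegner point in $A(E)$. It is non-zero exactly when $r_\an(A/E)=1$, and then $A(E)$ has rank one. Second, a modular elliptic curve with a prime of multiplicative reduction and $L(A/F,1)\ne0$ has $\Sel(A/F)=0$.

\subsection{Rank two}
\begin{proof}[Proof of Theorem \ref{thmA}]
Both $A$ and $A^E$ have root number $-1$. By Theorem \ref{thmC}, only the two components with $|S_1|=|S_2|=1$ can be non-zero. Each is a non-zero rational multiple of a tensor product of a Heegner point on $A$ and one on $A^E$. By Lemma \ref{sign}, these points lie in $A(F)_\Q$ and $A^E(F)_\Q$. The auxiliary twists have analytic rank zero. So the first point is non-zero exactly when $L'(A/F,1)\ne0$, in which case it spans $A(F)_\Q$. The same holds for $A^E$, and the theorem follows.
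\end{proof}

\subsection{An Euler system}
By Theorem \ref{thmC}, Theorem \ref{thmB} follows from the next statement, applied to each of the two factors.

\begin{theorem}\label{CM}
Let $E/F$ be CM, and let $(A,E,\Sigma)$ satisfy Assumption \ref{Heeg}, where $A$ has a prime of multiplicative reduction. Suppose that $\pr_{\Sigma,\emptyset}(\mP_{A,E,\Sigma})\ne0$ and that $F_\p=\Q_p$ for all $\p\in\Sigma^+$. Then $\dim\Sel(A/F)\le|\Sigma|$.
\end{theorem}

The case $\Sigma=\emptyset$ was recalled above. Otherwise, choose the $l_\p$ so that \eqref{def} is non-zero. Fix $\p_0\in\Sigma$ and put $\Sigma^\circ=\Sigma\setminus\{\p_0\}$. Scale $\widetilde c$ to be integral, and shrink $K$ at a prime not above $p$ so that it is neat. Write $V=V_pA$ and $\mathsf T=T_pA$.

For a compact open subgroup $K^\circ\subset G_{\Sigma^\circ}$, let $Y_{K^\circ}$ be the Shimura curve over $F$ of level $KK^\circ$ obtained by changing the invariants of $B$ at $\p_0$ and at one real place. By \v Cerednik--Drinfeld, over $E_{\p_0}$ it is a union of Mumford curves uniformized by subgroups of $G(F)$. For a compact subgroup $\Delta\subset G_{\Sigma^\circ}$, let $\mathbb T_\Delta$ be the inverse limit, over $K^\circ\supset\Delta$, of the $p$-adic Tate modules of the Jacobians.

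Let $w\in\bigotimes_{\p\in\Sigma^\circ}\cE_\p$ be fixed by $\Delta$. Modulo $p^m$, the function $(g,e)\mapsto\widetilde c\,(g^\Sigma K\otimes1_e\otimes g_{\Sigma^\circ}w)$ is a harmonic cochain on the dual graph of some $Y_{K^\circ}$. Harmonic cochains are dual to the toric part of the Tate module. So we obtain a continuous Hecke eigenfunctional $c_w$ from the toric part of $\mathbb T_\Delta$ to the toric part $\Z_p(1)$ of $\mathsf T$.

\begin{lemma}\label{Psi}
The functional $c_w$ extends to a continuous map $\Psi_w\colon\mathbb T_\Delta\to V$ that commutes with $G_F$ and with the Hecke operators. It is linear in $w$, compatible with shrinking $\Delta$, and has denominators bounded independently of $w$.
\end{lemma}
\begin{proof}
Choose $\gamma\in G_{E_{\p_0}}$ on which the cyclotomic character is not $1$. It acts trivially on the quotients by the toric parts, so $c_w\circ(\gamma-1)$ is defined on $\mathbb T_\Delta$. This functional factors through the largest torsion-free Hausdorff quotient on which the Hecke operators act as on $\pi$. By the Eichler--Shimura relation and Chebotarev's theorem, every element of $G_F$ satisfies on this quotient its characteristic polynomial on $V$. As $V$ is absolutely irreducible, $\Q_p[G_F]$ then acts through $\mathrm{End}(V)$, by \cite{BLR}.

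Choose $r_i,r'_i\in\Q_p[G_F]$ with $\sum r_i(\gamma-1)r_i'=1$ in $\mathrm{End}(V)$, and put
\[
\Psi_w=\sum_ir_i\circ c_w\circ(\gamma-1)\circ r_i'.
\]
Writing the quotient, tensored with $\Q$, as a sum of copies of $V$, we see that this is the unique equivariant map with $(\gamma-1)\Psi_w=c_w(\gamma-1)$. Since $\gamma-1$ is a non-zero scalar on the toric part, $\Psi_w$ extends $c_w$. The other properties are visible from the formula.
\end{proof}

We rescale so that all $\Psi_w$ take values in $\mathsf T$. Let $\n$ run over the square-free products of primes $\fl$ that are inert in $E$ and lie outside a fixed finite set. The CM points of conductor $\n$ form a compatible system $x_\n$ on the curves with $K^\circ\supset T_{\Sigma^\circ}$. They are defined over an abelian extension $E[\n]$ of $E$ that is unramified at $p$ and totally split at $\Sigma$. The group $\Gal(E[\n]/E[1])$ is a product of cyclic groups $\langle\sigma_\fl\rangle$ of orders $\No\fl+1$. The trace of $x_{\n\fl}$ is $T_\fl x_\n$, and $x_{\n\fl}\equiv\Fr_\fl\,x_\n$ modulo the primes above $\fl$ \cite[\S4]{Ne}.

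For a fixed good prime $v$, the operator $T_v^2-(\No v+1)^2$ is non-zero on $\pi$, and it produces divisors of degree zero on every component. Apply it to $x_\n$, and then apply the Kummer map and $\Psi_w$ with $w=\lambda_{\Sigma^\circ}$. We obtain classes
\[
z_\n\in H^1(E[\n],\mathsf T).
\]
Let $z\in H^1(F,\mathsf T)$ be the corestriction of $z_1$.

\begin{lemma}\label{loc}
\begin{itemize}
\item[(a)] The class $z$ is a Kummer class at $\p_0$, and $l_{\p_0}(z)\ne0$.
\item[(b)] The class $z_\n$ is a Kummer class at each place above $p$ that does not lie above $\Sigma^\circ$.
\item[(c)] At each place above a minus prime $\p\in\Sigma^\circ$, the class $z_\n$ is orthogonal under the Tate pairing to the kernel of $l_\p$ on $\widehat A(E_\p)$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) On a Mumford curve, a divisor of degree zero lifts to the torus uniformizing the Jacobian, and the lift is given by multiplicative integration against harmonic cochains (Manin--Drinfeld). As $\Psi_w$ extends $c_w$, the localization of the corestriction of $z_1$ to $E$ is the Kummer class of the integral against $c_w$. Applying $l_{\p_0}$ gives a non-zero multiple of \eqref{def}. Corestriction to $F$ doubles this value, since $l_{\p_0}$ is invariant under $\sigma_{\p_0}$ on $\widehat A(E_{\p_0})$.

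(b) At such a place the level of the tower is fixed, so only finitely many inertial types occur. By local-global compatibility \cite{Ca}, all the Jacobians become semistable over a single finite extension. Consider the extension of $\Z_p$ by $\mathsf T$ defined by $z_\n$. Modulo $p^m$, it is a quotient of the direct sum of $\mathsf T$ and the Tate module of a $1$-motive $[\Z\to\mathrm{Jac}]$. Liu's theorem \cite{Li} says that a representation is semistable if, for every $m$, its reduction modulo $p^m$ is a quotient of two lattices in a semistable representation with Hodge--Tate weights in a fixed interval. Hence $z_\n$ lies in $H^1_g$, which for an elliptic curve is the Kummer image \cite[Example 3.11]{BK}.

(c) Let $\partial\in\Hom(G_{E_\p},\Z_p)$ be the image of $z_\n$ under $\mathsf T\to\mathsf T/\Z_p(1)$. Identify $\PP$ with $T_\p$. Then $\lambda$ is the homomorphism $\pm2l_\p$, up to a constant. Let $\Delta_m\subset T_\p$ be the kernel of its reduction modulo $p^m$. Choose a $\Delta_m$-invariant function $\varphi_m\in\St$ with $\varphi_m\equiv\lambda$ modulo $p^m$.

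Replace $\lambda$ by $\varphi_m$ in $w$, and lift the CM point to level $\Delta_m$. By Shimura reciprocity, we get a class over the local class field of $\Delta_m$, congruent to $z_\n$ modulo $p^m$. Since $\varphi_m$ is smooth, the level at $\p$ is now fixed. So the proof of (b) shows that this is a Kummer class, and it dies in $\mathsf T/\Z_p(1)$. Thus $\partial$ vanishes modulo $p^m$ on the Galois group of that class field, for every $m$. Under local reciprocity, $\partial$ is therefore a multiple of $l_\p$. Finally, the Tate pairing of $z_\n$ with the point defined by $a\in E_\p^\times$ is $\pm\partial(a)$.
\end{proof}

\subsection{The descent}
The curve $A$ has no complex multiplication. By Serre's theorem, $G_E$ has open image in $\mathrm{Aut}(\mathsf T)$, and so $A(E^{\mathrm{ab}})[p^\infty]$ is finite. Let $\cc\in G_F$ be a complex conjugation. Suppose that the Frobenius of every $\fl\mid\n$ acts as $\cc$ on $E(A[p^m])$. We multiply all the classes by a fixed power of $p$. Kolyvagin's derivative $\prod_\fl\sum_ii\sigma_\fl^i$ of $z_\n$ then descends to $E[1]$ modulo $p^m$, and corestriction gives $\kappa_\n\in H^1(E,A[p^m])$. Regarding $\sigma_\fl$ as a generator of tame inertia, we have the usual relation
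\begin{equation}\label{fs}
\kappa_{\n\fl}(\sigma_\fl)=\pm\Fr_\fl\cdot\kappa_\n(\Fr_\fl^2).
\end{equation}

Our classes need not come from points of $A$, so we check \eqref{fs} on cocycles. Let $y$ and $y'$ be the derivatives of $z_\n$ and $z_{\n\fl}$ at the primes dividing $\n$. By Shapiro's lemma, $y'$ is a cocycle $\sum y_i\otimes\sigma_\fl^i$ over $E[\n]$, and we may arrange that $\sum y_i=a_\fl\,y$. Its derivative at $\fl$ descends to $\pm\sum iy_i$. At a place above $\fl$, the cocycles $y$ and $y'$ are the coboundaries of unique vectors $\beta,\beta'\in V$. The Shapiro cocycle is the coboundary of a vector $\sum\beta_i\otimes\sigma_\fl^i$, with $\beta_i\equiv\beta'$ modulo $\mathsf T$ and $\sum\beta_i=a_\fl\beta$. Hence
\[
\sum_iiy_i(\sigma_\fl)\equiv a_\fl\beta-(\No\fl+1)\beta'\pmod{p^m\mathsf T}.
\]
The congruence between CM points gives $\beta'\equiv\Fr_\fl\beta$ modulo $\mathsf T$. Now \eqref{fs} follows from the identity $a_\fl-(\No\fl+1)\Fr_\fl=-\No\fl\cdot\Fr_\fl^{-1}(\Fr_\fl^2-1)$.

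\begin{proof}[Proof of Theorem \ref{CM}]
We show that $(l_\p)_\p\colon\Sel(A/F)\to\Q_p^\Sigma$ is injective. Suppose that $s\ne0$ lies in the kernel. After scaling, $s\in H^1(F,\mathsf T)$, and $s$ is locally trivial at the plus primes (which have degree one) and at the bad places not above $p$. By Lemma \ref{loc}(a), $z$ and $s$ are linearly independent. Call an element that depends on $m$ \emph{large} if its order is at least $p^{m-k}$, for a constant $k$.

The map $(z,s)\colon G_{E(A[p^\infty])}\to\mathsf T^2$ has open image, because the image of Galois is open and contains non-trivial scalars. Choose $g$ in this group with $s(g)=0$ and $(1+\cc)z(g)\ne0$. For each $m$, choose $\fl$ with Frobenius $\cc g$ on the extension of $E(A[p^m])$ cut out by $z$ and $s$ modulo $p^m$. Then $s$ is trivial modulo $p^m$ over $E_\fl$, while $z(\Fr_\fl^2)=(1+\cc)z(g)$ is large.

Put $\kappa^-=(1-\cc)\kappa_\fl$. Frobenius inverts $\sigma_\fl$, so \eqref{fs} gives
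\[
\kappa^-(\sigma_\fl)=(1+\cc)\,\kappa_\fl(\sigma_\fl)=\pm z(\Fr_\fl^2).
\]
The image of $G_{E(A[p^m])}$ under $\kappa^-$ is thus a Galois submodule with a large element. So it contains $p^kA[p^m]$ for a constant $k$. The same holds for $s$. A group is not the union of two proper subgroups. Hence there is $g'\in G_{E(A[p^m])}$ for which both $(1-\cc)\kappa^-(g')$ and $(1+\cc)s(g')$ are large.

Choose $\fl'\neq\fl$ with Frobenius $\cc g'$ on the extension of $E(A[p^m])$ cut out by $\kappa^-$ and $s$. By \eqref{fs},
\[
(1-\cc)\,\kappa_{\fl\fl'}(\sigma_{\fl'})=\pm(1-\cc)\kappa^-(g'),\qquad s(\Fr_{\fl'}^2)=(1+\cc)s(g').
\]
These are large elements in opposite eigenspaces of $\cc$, so their Weil pairing is large. It follows that the local Tate pairing of $\kappa_{\fl\fl'}$ and $s$ at $\fl'$ is large.

All the other local pairings have bounded order.
\begin{itemize}
\item At $\fl$, at the plus primes and at the bad places not above $p$, the class $s$ is trivial.
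\item At the remaining places not above $p$, both classes are unramified.
\item The minus primes of $\Sigma^\circ$ split completely in $E[\fl\fl']$, so the pairing there vanishes by Lemma \ref{loc}(c).
\item At the other places $v\mid p$, Lemma \ref{loc}(b) shows that the image of $\kappa_{\fl\fl'}$ in $H^1(E_v,A)$ dies in an unramified extension. It is therefore killed by the order of the component group \cite[I.3.8]{Mi}.
\end{itemize}
For large $m$, this contradicts the vanishing of the sum of the local pairings.
\end{proof}

\begin{remark}
Suppose that $F_\p=\Q_p$ for all $\p\in S$, that $r_\alg(A/E)\ge r$, and that $\pr_{S_1,S_2}(\mP_{A,E,S})\neq0$. By Theorem \ref{thmB}, $A(F)$ and $A^E(F)$ have ranks $|S_1|$ and $|S_2|$, and the $p$-part of the Tate--Shafarevich group of $A_{/E}$ is finite. The injectivity just proved shows that this component is a $\Q_p^\times$-multiple of the same component of the determinant of a basis of $A(E)_\Q$. By Theorem \ref{thmC}, the multiple is rational as soon as Conjecture \ref{conj}(i) holds for CM extensions.
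\end{remark}

\end{document}
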